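# Effective finiteness of totally geodesic surfaces in hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a non-arithmetic hyperbolic 3-manifold of finite volume, and let $V=\max(2,\operatorname{vol}M)$. We prove that the immersed totally geodesic surfaces of finite area in $M$ have total area at most $\exp(V^C)$, where $C$ is absolute. This makes the finiteness theorem of Margulis–Mohammadi and Bader–Fisher–Miller–Stover effective in dimension three, and uniform over all manifolds of bounded volume. We also give a formula for Solan's critical exponent gap. Both results follow from one isoperimetric inequality.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^3$ be an oriented hyperbolic 3-manifold of finite volume, and put $V=\max(2,\operatorname{vol}M)$. For an oriented geodesic plane $P$, let $\Gamma_P$ be its stabilizer in $\Gamma$. We call $\Gamma_P\backslash P$ a *leaf*. Let $\Sigma(M)$ be the disjoint union of the leaves, one for each $\Gamma$-orbit of planes. The leaves of finite area are the oriented immersed totally geodesic surfaces of $M$, where finite covers are not counted again.

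### Previous results

Answering a question of Reid and McMullen, Margulis–Mohammadi [MM] (closed 3-manifolds) and Bader–Fisher–Miller–Stover [BFMS] (in general) proved that a non-arithmetic $M$ has finitely many leaves of finite area. Solan [So] proved that there is $\varepsilon_\Gamma>0$ such that every other leaf has critical exponent $\delta(\Gamma_P)\le1-\varepsilon_\Gamma$.

These proofs pass to limits of measures. They bound neither the number of surfaces, nor their areas, nor $\varepsilon_\Gamma$. Solan asks for an effective formula for $\varepsilon_\Gamma$ in [So, §1.5].

Effective results were known in special situations.

- For Gromov–Piatetski-Shapiro hybrids, Lindenstrauss–Mohammadi [LM] bound the number of surfaces in terms of the volume, the mixing rate, an injectivity radius and the area of the gluing surface.
- Basilio–Lee–Malionek [BLM] give an algorithm that finds the embedded totally geodesic surfaces.
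- For complex submanifolds of non-arithmetic ball quotients, Baldi–Urbanik [BU] give an algorithm, and Hu–Zhang [HZ] give a bound linear in the volume. These proofs use variations of Hodge structure and do not cover real hyperbolic manifolds.

I know of no earlier bound valid for all non-arithmetic hyperbolic 3-manifolds.

### New results

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $M$ be non-arithmetic and put $N=\exp(V^C)$. Then every compact subsurface $\Omega\subset\Sigma(M)$ with piecewise smooth boundary, connected or not, satisfies*
$$\operatorname{area}\Omega\le N\,(1+\operatorname{length}\partial\Omega).$$

In the next two theorems, $M$ and $N$ are as in Theorem A.

**Theorem B.** *The leaves of finite area have total area at most $N$. In particular there are at most $N$ of them.*

Infinitely many hyperbolic 3-manifolds can share a volume bound, and their systoles can tend to zero. So Theorem B is stronger than [MM, BFMS] even qualitatively. For example, it gives one bound for all non-arithmetic hyperbolic Dehn fillings of a given cusped manifold.

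**Theorem C.** *Let $s_M$ be the minimum of $1$ and the length of the shortest closed geodesic of $M$. Every leaf of infinite area satisfies*
$$\delta(\Gamma_P)\le1-\frac{s_M^2}{16N^2}.$$

This answers Solan's question, since a lattice with torsion may be replaced by a torsion-free subgroup of finite index.

**Corollary D.** *There is an algorithm which, given an exact Dirichlet domain of a closed non-arithmetic $M$, lists all its closed immersed totally geodesic surfaces.*

The exponent $C$ is not optimized, and I do not claim that exponential growth is sharp.

### Method

Suppose Theorem A fails. Section 3 shows that $\Omega$ equidistributes at exponentially small scales. It uses Ratner's shearing mechanism, as in [EMV], but needs no spectral gap for the leaves. Section 4 uses heights to select a Galois conjugate of $\Gamma$ that is quantitatively unbounded and nondegenerate. Section 5 constructs finite-time boundary maps for this conjugate and shows that they almost preserve circles. The use of circle-preserving boundary maps comes from [MM].

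Section 6 replaces superrigidity by a stability theorem. Three pencils of circles turn an almost circle-preserving map into an almost homomorphism of the circle group, which can be corrected as in [BLR]. Section 7 derives the contradiction.

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

## 2. Geometry and a cocycle

Put $G=\mathrm{PSL}_2(\mathbb C)$, $H=\mathrm{PSL}_2(\mathbb R)$, $K_H=\mathrm{PSO}(2)$ and $X=\Gamma\backslash G$. Give $X$ its Haar probability measure $m_X$ and the metric induced by a fixed left-invariant metric on $G$. Let $o\in\mathbb H^2\subset\mathbb H^3$ be the standard base point, and put $\ell(g)=d(o,go)$. A function on $\mathbb H^3$ is also regarded as a function on $G$, through $g\mapsto go$.

Fix a small Margulis constant $\varepsilon_0$. The thin part of $\mathbb H^3$ is a disjoint union of horoballs and tubes. Let $D(p)$ be the distance from $p$ to the thick part. The volume formulas for cusps and tubes, and packing around a nearest thick point, give
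$$m_X(D\ge t)\le e^{-2t},\qquad \#\{\gamma\in\Gamma:d(p,\gamma p)\le10\}\le Ce^{4D(p)}.\tag{2.1}$$

A chord of length $t$ in a horoball or tube can be replaced by a boundary path of length at most $\pi\sinh(t/2)$. For a tube of radius $r$, this follows from
$$\sinh^2(t/2)=\sinh^2(a/2)\cosh^2r+\sin^2(\theta/2)\sinh^2r,$$
where $a$ and $\theta$ are the axial and angular displacements. Hence two thick points at distance $t$ are joined by a thick path of length at most $Ce^t$.

Choose a maximal $\Gamma$-invariant $(\varepsilon_0/100)$-separated set $\mathcal N$ in the thick part. Call two of its points *adjacent* if their distance is at most $\varepsilon_0/10$. The resulting graph is connected, has bounded degree, and has at most $CV$ vertex orbits. Adjacent vertices lie in different orbits. Choose a connected set $\mathcal N_0$ of orbit representatives and a vertex $n_0\in\mathcal N_0$.

Define $\alpha:\mathbb H^3\to\Gamma$ by $\alpha(p)=\gamma$ if the point of $\mathcal N$ nearest to $p$ lies in $\gamma\mathcal N_0$, breaking ties equivariantly. It is constant on the ball $B_n$ of radius $\varepsilon_0/300$ about each $n\in\mathcal N$. Put
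$$S=\{\alpha(n)^{-1}\alpha(n'):n,n'\text{ adjacent or equal}\},\qquad \beta(x,g)=\alpha(x)^{-1}\alpha(xg).$$
Then $S$ is a symmetric generating set, $1\in S$, and $\#S\le CV$. For $s\in S$, an edge path of length at most $CV$ joins $n_0$ to $sn_0$. Fix an absolute $C_0\ge1$ such that each $s\in S$ moves each point of $B_{n_0}$ by at most $C_0V$.

The map $\beta$ is a cocycle on $X\times G$. Writing $|\cdot|$ for word length, we have
$$|\alpha(p)^{-1}\alpha(q)|\le Ce^{d(p,q)+D(p)+D(q)}.$$
Subdivide a geodesic into unit steps and apply (2.1) at each subdivision point. For $T\ge1$ and $\ell(g)\le T$, this gives
$$m_X\{x:|\beta(x,g)|>CT^2/\eta\}\le\eta.\tag{2.2}$$

A unit ball centered at depth at most $t$ meets at most $Ce^{2t}$ Voronoi cells of $\mathcal N$. The walls meeting it lie in at most $Ce^{4t}$ planes. Optimizing $t$ with (2.1) gives
$$m_X\{x:\alpha\text{ is not constant on }B(xo,r)\}\le Cr^c.\tag{2.3}$$

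Finally, let $\mathsf P$ denote averaging over unit balls of $\mathbb H^3$. On a spectral subspace where the positive Laplacian is at least $\lambda$, its norm is at most $1-c\min(1,\lambda)$. By [DR], the Laplacian on mean-zero functions on $M$ is at least $cV^{-2}$.

## 3. Equidistribution

In this section $M$ may be arithmetic. The $H$-orbits in $X$ are the unit tangent bundles of the leaves. Let $Y$ be a finite union of distinct $H$-orbits, with Haar measure $dy$ projecting to area.

Let $F_0$ be a compactly supported Lipschitz function on the corresponding leaves, with values in $[0,1]$. Suppose that
$$\mathcal A:=\int F_0\ge1/\varepsilon,\qquad\int|\nabla F_0|\le\varepsilon\mathcal A.$$
Put $F(y)=\int_HF_0(yh)\chi(h)\,dh$, where $\chi$ is a fixed smooth bi-$K_H$-invariant probability density supported in $\{\ell\le1\}$. Extend $F$ by zero to $X$. We call $\mu=F\,dy/\mathcal A$ an *$\varepsilon$-Følner measure*.

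If the inequality of Theorem A fails with $N=1/\varepsilon$, then approximating $1_\Omega$ produces such a measure.

**Theorem 3.1.** *Let $B\ge3$ and $0<\eta<1/2$, and suppose $\log(1/\varepsilon)\ge(V\eta^{-1}\log B)^C$. Then $|\mu(\varphi)-m_X(\varphi)|\le\eta$ for every $B$-Lipschitz function $\varphi:X\to[-1,1]$.*

The measure $\mu$ is $K_H$-invariant, and $\int|\nabla F|\le C\varepsilon\mathcal A$. Therefore
$$|\mu(\varphi(\cdot\,h))-\mu(\varphi)|\le C\varepsilon\,\ell(h)\|\varphi\|_\infty\qquad(h\in H).\tag{3.1}$$

Let $\mathfrak r=i\,\mathfrak{sl}_2(\mathbb R)\cong\mathbb R^{2,1}$, with its standard $K_H$-invariant Euclidean norm. Fix a small absolute $r_0$, so that the cosets $e^wH$ with $w\in\mathfrak r$ and $|w|\le r_0$ are distinct. Then
$$\sum_{|w|\le r_0}\ \sup_{h\in H,\ \ell(h)\le1}(F+|\nabla F|)(xe^wh)\le Ce^{4D(x)}\mathcal A.\tag{3.2}$$
Indeed, each term is at most $C\int_{\ell(h)\le2}F_0(xe^wh)\,dh$, and (2.1) bounds how often a point of $Y$ is counted.

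### Non-concentration

The next two lemmas are infinitesimal forms of the Margulis function method; compare [MO].

**Lemma 3.2.** $\mu(D\ge t)\le C(e^{-t/2}+\varepsilon)$.

*Proof.* In a tube of radius $r_*$, put $b=\log\cosh r_*-\log\cosh r$, where $r$ is the distance to the axis. Elsewhere put $b=D$. Then $D-\log2\le b\le D$ and $|\nabla b|\le1$.

The Hessian of $-b$ has eigenvalues $\operatorname{sech}^2r,\tanh^2r,1$ in a tube, and $0,1,1$ in a horoball. So $-\operatorname{div}\nabla b\ge1$ along every leaf, wherever $b>0$.

Let $\psi(a)=\min(1,e^{(a-t)/2})-e^{-t/2}$. Apply the divergence theorem on the leaves to $F\psi(b)\nabla b$. It gives
$$\mu(\psi(b))\le\mu(\psi'(b))+C\varepsilon.$$
Since $\psi'\le(\psi+e^{-t/2})/2$, we get $\mu(\psi(b))\le e^{-t/2}+C\varepsilon$. ∎

**Lemma 3.3.** *For $\varepsilon\le r\le r_0$,*
$$\mu\Big\{y:\sum_{|w|\le r}F(ye^w)>r^c\mathcal A\Big\}\le Cr^c.$$

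*Proof.* Consider pairs $(y,w)$ with $y,ye^w\in Y$. The group $H$ acts on them by $(y,w)h=(yh,\operatorname{Ad}(h^{-1})w)$. The measure $dy\times\text{counting}$ is Haar measure on each orbit. It is therefore preserved by the $H$-equivariant involution $(y,w)\mapsto(ye^w,-w)$.

Let $E_1,E_2\in\mathfrak{sl}_2(\mathbb R)$ generate the unit speed geodesic flows in two orthogonal directions. They define divergence-free vector fields on $Y$. Put $f(w)=\log|w|$ and $a=w_0^2/|w|^2$, where $w_0$ is the timelike coordinate. Direct calculation gives
$$|E_if|\le1,\qquad(E_1^2+E_2^2)f=2-6a+8a^2\ge7/8.$$

Set $\theta=1/16$ and $n_*=r^{\theta/2}\mathcal A$, and define
$$\omega(w)=\big(\min(1,(r/|w|)^\theta)-(r/r_0)^\theta\big)_+,\qquad n(y)=\sum_{w\ne0}F(ye^w)\omega(w),$$
$$Z_i(y)=\frac{\sum_{w\ne0}F(ye^w)\omega(w)E_if(w)}{n_*+n(y)},\qquad \mathcal E(y)=\sum_{|w|\le r_0}\big(|\nabla F|+(r/r_0)^\theta F\big)(ye^w).$$
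Then $|Z_i|\le1$ and $\sum_w|E_i(F(ye^w)\omega(w))|\le\theta n+\mathcal E$. Hence
$$E_1Z_1+E_2Z_2\ge\frac{\frac78n-4(\theta n+\mathcal E)}{n_*+n}\ge\frac n{2(n_*+n)}-\frac{4\mathcal E}{n_*}.$$

Let $\zeta$ be a 1-Lipschitz cutoff that equals $1$ on $\{D\le t\}$ and $0$ on $\{D\ge t+1\}$. The involution and (3.2) give $\mu(\zeta\mathcal E)\le Ce^{4t}(\varepsilon+r^\theta)\mathcal A$. Integrate the last display against $\zeta\,d\mu$, integrate by parts, and use Lemma 3.2. This gives
$$\mu(n\ge n_*)\le C\big(e^{-t/2}+\varepsilon+e^{4t}r^{\theta/2}\big).$$
Take $e^t=r^{-\theta/16}$. We may assume $r$ is small. The sum in the lemma is then at most $1+2n$, and $1\le r\mathcal A$. ∎

### Additional invariance

Write $u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$ and $v_t=u_{it}$.

**Lemma 3.4.** *Let $\psi:X\to[-1,1]$ be $B$-Lipschitz, with $|\psi(xv_t)-\psi(x)|\le2|t|$. If $\log(1/\varepsilon)\ge(\eta^{-1}\log(BV))^C$, then $|\mu(\psi(\cdot\,v_1))-\mu(\psi)|\le C\eta$.*

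*Proof.* We may assume $\eta$ is small. Put $\psi_0=\psi$, $\psi_1=\psi(\cdot\,v_1)$ and $A_T\psi(x)=T^{-1}\int_0^T\psi(xu_t)\,dt$. Let
$$J_0=\lceil C\log(B/\eta)\rceil,\qquad J_1=\lceil(\eta^{-1}\log(BV))^C\rceil,$$
with the second constant chosen after the first. By hypothesis we may assume $\varepsilon\le2^{-J_1}$. Below, $J_0\le j<J_1$ and $T_j=2^{j/2}$. Put $T_*=\eta^{-2}2^{J_1/2}$.

*Step 1: averages are steady at most scales.* Call $x$ *$j$-steady* if both functions $T\mapsto A_T\psi_i(x)$ oscillate by at most $\eta^2$ on $[\eta^2T_j,\eta^{-2}T_j]$.

The multiplier $\phi(\lambda)=(e^{i\lambda}-1)/(i\lambda)$ satisfies
$$\sum_j|\phi(aT_j\lambda)-\phi(T_j\lambda)|^2\le C(1+|\log a|).$$
Apply Plancherel's theorem to $t\mapsto\psi_i(xu_t)1_{[0,2T_*]}(t)$, and average in $x$ using (3.1). For $a\in[\eta^2,\eta^{-2}]$, this yields
$$\sum_j\|A_{aT_j}\psi_i-A_{T_j}\psi_i\|^2_{L^2(\mu)}\le C\log(1/\eta).$$
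Since $A_T\psi_i$ is 2-Lipschitz in $\log T$, it suffices to test $\eta^{-3}$ values of $a$. Chebyshev's inequality gives $\sum_j\mu(\text{not }j\text{-steady})\le\eta^{-9}$.

Let $\mathcal B_j$ be the set of $x$ such that $xk$ fails to be $j$-steady for more than an $\eta$-fraction of $k\in K_H$. Then $\sum_j\mu(\mathcal B_j)\le\eta^{-10}$.

*Step 2: most points have a partner.* Call $y$ *paired* if there are $j$ and $z\in\mathfrak{sl}_2(\mathbb C)$ with
$$y,ye^z\notin\mathcal B_j,\qquad|z|\le C2^{-j},\qquad|\operatorname{Im}z|\ge c2^{-j}.$$
We claim that $\mu(\text{paired})\ge1-C\eta$.

For $x\in X$, let $\nu_x$ be the atomic measure on $\{|w|\le r_0\}$ with weights $F(xe^w)$. Sample $(x,w)$ proportionally to $d\nu_x(w)\,dm_X(x)$. The Jacobian of $(y,w)\mapsto ye^{-w}$ depends only on $w$. So $y=xe^w$ has law $\mu$, and the total mass before normalization is an absolute constant times $\mathcal A/\operatorname{vol}M$.

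Put $n_j=\nu_x(B(w,2^{-j}))$. Let $n_j^*$ be the part of this mass coming from those $w'$ with $xe^{w'}\in\mathcal B_j$. For any finite measure $\nu$ on $\mathbb R^3$, the integral of $1/\nu(B(w,r'))$ against $\nu$ over a ball of radius $r\ge r'$ is at most $C(r/r')^3$. With Fubini's theorem, this gives
$$\mathbb E\frac{n_j^*}{n_j}\le C\mu(\mathcal B_j),\qquad\mathbb E\frac{n_j}{n_{j+1}}\le C,\qquad\mathbb E\frac1{n_{J_0}}\le\frac{C8^{J_0}V}{\mathcal A}.$$
Thus, with probability $1-O(\eta)$,
$$\sum_j\Big(1_{\mathcal B_j}(y)+\frac{n_j^*}{n_j}\Big)\le\eta^{-11},\quad\max_j\frac{n_j}{n_{j+1}}\le\frac{J_1}\eta,\quad n_{J_0}\ge\frac{\eta\mathcal A}{8^{J_0}V},\quad n_{J_1}\le2^{-cJ_1}\mathcal A.$$
For the last bound, write $xe^{w'}=ye^{w''}h$ with $|w''|,\ell(h)\le C2^{-J_1}$. By (3.2), omitting $h$ changes the sum by at most $C2^{-J_1}e^{4D(y)}\mathcal A$. Now apply Lemmas 3.2 and 3.3.

Suppose these four bounds hold and $y$ is not paired. For each $j$, either $y\in\mathcal B_j$, or every atom in the annulus $2^{-j-1}<|w'-w|\le2^{-j}$ is counted by $n_j^*$. Hence $\sum_j(1-n_{j+1}/n_j)\le\eta^{-11}$. Since $\log a\le(1-1/a)(1+\log a)$ for $a\ge1$,
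$$cJ_1-3J_0-\log(V/\eta)\le\log\frac{n_{J_0}}{n_{J_1}}\le\eta^{-11}\big(1+\log(J_1/\eta)\big).$$
This contradicts the choice of $J_1$, and proves the claim.

*Step 3: shearing.* Let $y$ be paired. The imaginary part of the lower left entry $\lambda$ of $\operatorname{Ad}(k^{-1})z$ is a trigonometric polynomial of degree one on $K_H$, of size comparable to $2^{-j}$. So, outside an $O(\eta)$-fraction of $k$, both $x=yk$ and $x'=ye^zk$ are $j$-steady, and $|\operatorname{Im}\lambda|\ge\eta^22^{-j}$.

Put $t_0=|\operatorname{Im}\lambda|^{-1/2}\in[cT_j,T_j/\eta]$. For $0\le t\le2t_0$, conjugation by $u_t$ gives
$$d\big(x'u_t,\ x\,u_{t-t^2\operatorname{Re}\lambda}\,v_{-t^2\operatorname{Im}\lambda}\big)\le\eta^{-C}2^{-j/2}\le\eta/B.$$
The time change $t\mapsto t-t^2\operatorname{Re}\lambda$ alters averages over intervals of length $\eta t_0$ by $O(\eta)$.

Average over $[0,\eta t_0]$. Steadiness gives $A_{t_0}\psi_i(x')=A_{t_0}\psi_i(x)+O(\eta)$ for $i=0,1$.

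Next average over $[t_0,(1+\eta)t_0]$. By steadiness, such averages equal $A_{t_0}\psi_i+O(\eta)$. On this interval $|t^2\operatorname{Im}\lambda|=1+O(\eta)$. So $A_{t_0}\psi_i(x')=A_{t_0}\psi_{1-i}(x)+O(\eta)$ for one value of $i$, determined by the sign of $\operatorname{Im}\lambda$.

Since $\mu$ is $K_H$-invariant, we have shown the following. Outside a set of $\mu$-measure $O(\eta)$, each $x$ has some $T(x)\in[1,T_*]$ with
$$|A_{T(x)}(\psi_0-\psi_1)(x)|\le C\eta.$$
Cover an orbit segment of length $T_*/\eta$ greedily by disjoint intervals of this kind. Only exceptional times, and a final interval of length at most $T_*$, remain uncovered. Integrate over the initial point and use (3.1). ∎

*Proof of Theorem 3.1.* Let $\eta'>0$ be a small parameter, and put $M_r\varphi(x)=r^{-1}\int_0^r\varphi(xv_t)\,dt$. Choose a diagonal $a\in H$ with $v_ta=av_{rt}$, and apply Lemma 3.4 to $x\mapsto M_r\varphi(xa)$. Since $2M_{2r}\varphi=M_r\varphi+M_r\varphi(\cdot\,v_r)$, (3.1) gives
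$$|\mu(M_{2r}\varphi)-\mu(M_r\varphi)|\le C\eta'\qquad(\eta'/B\le r\le1/\eta').$$
At the lower end of this range, $M_r\varphi$ is within $C\eta'$ of $\varphi$. At the upper end, it is invariant under $v_t$, $|t|\le1$, up to $C\eta'$. Telescoping for $\varphi$ and for its translate gives
$$|\mu(\varphi(\cdot\,g))-\mu(\varphi)|\le C\eta'\log(B/\eta')$$
for $g=v_t$ with $|t|\le1$. Every $g$ with $\ell(g)\le1$ is a product of boundedly many such elements and bounded elements of $H$. So the estimate holds for all these $g$.

Iterating $n$ times gives $|\mu(\mathsf P^n\varphi)-\mu(\varphi)|\le Cn\eta'\log(C^nB/\eta')$. On the other hand, (2.1) and the spectral gap of $M$ give
$$|\mathsf P^n\varphi(x)-m_X(\varphi)|\le CV^{1/2}e^{2D(x)}(1-cV^{-2})^{n-2}.$$
Take $n=\lceil CV^2\log(V/\eta)\rceil$ and $1/\eta'=(V\eta^{-1}\log B)^C$, and use Lemma 3.2. ∎

**Corollary 3.5.** *Let $T\ge1$, and let $h_1,\dots,h_4\in G$ satisfy $\ell(h_i)\le T$. If $\log(1/\varepsilon)\ge(VT/\eta)^C$, then every event determined by $(\beta(x,h_i))_{i\le4}$ has the same probability under $\mu$ and $m_X$, up to $\eta$.*

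*Proof.* Put $r=(\eta e^{-T})^C$. By (2.3), the tuple is constant on the $r$-ball about $x$, outside a set of $m_X$-measure $\eta/2$. So the indicator of the event has a $(1/r)$-Lipschitz minorant with values in $[0,1]$ that loses at most $\eta/2$ in $m_X$-integral. Apply Theorem 3.1, and then repeat with the complementary event. ∎

## 4. Choosing a Galois conjugate

From now on $M$ is non-arithmetic. Lift and conjugate $\Gamma$ into $\mathrm{SL}_2(K)$, where $K\subset\mathbb C$ is a Galois number field. We use the following facts from [MR, Chapter 3 and Theorem 8.3.2].

- The invariant trace field $k_0$ is not real. It is generated by $\mathcal T=\{\operatorname{tr}(a^2b^2e^2):a,b,e\in S\}$. Write $d=[k_0:\mathbb Q]$.
- The subgroup $\Gamma^{(2)}$ generated by squares spans a quaternion algebra $\mathcal Q$ over $k_0$, and $\Gamma$ embeds in $\mathcal Q^\times/k_0^\times$.
- If all traces are integral, then $\Gamma^{(2)}$ spans an order $\mathcal O$ normalized by $\Gamma$. In that case non-arithmeticity means that $\mathcal Q$ splits at an archimedean place other than the given one.

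Consider all embeddings $\sigma$ of $K$ into $\mathbb C$ and into the fields $\overline{\mathbb Q}_p$, each with mass $1/[K:\mathbb Q]$. The product formula reads $\int\log|\sigma(a)|\,d\sigma=0$ for $a\in K^\times$. Let $1_\infty$ be the indicator of the archimedean embeddings, and put $\sigma'(a)=\sigma(\bar a)$.

Use Euclidean norms over $\mathbb C$ and maximum norms over $\overline{\mathbb Q}_p$. Define
$$L(\sigma)=\inf_{g\in\mathrm{GL}_2}\max_{s\in S}\log\|g\sigma(s)g^{-1}\|,\qquad\Lambda(\sigma)=L(\sigma)+L(\sigma')+1_\infty(\sigma),\qquad\mathsf h=\int L.$$
The number $2L(\sigma)$ is the minimal joint displacement of $S$ on $\mathbb H^3$ or on a Bruhat–Tits tree. It depends only on $\sigma|_{k_0}$. We need two known results.

- Breuillard's height gap theorem [Br] bounds below, by an absolute constant, the normalized height of a finite subset of $\mathrm{SL}_2(\overline{\mathbb Q})$ whose generated group is not virtually solvable. The normalized height of $S$ is at most $\mathsf h$. Hence $\mathsf h\ge c$ and $\int\Lambda\le C\mathsf h$.
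- By [BF, §§1.1–1.2], minimal joint displacement in a CAT(0) space is multiplied by at least $\sqrt n/2$ on passing from $S$ to $S^n$. In a $\delta$-hyperbolic space, it exceeds the largest translation length in $S^2$ by at most $C\delta$. Hence some element of $\sigma(S^{2n})$ has an eigenvalue $\lambda$ with
$$\log|\lambda|\ge\tfrac12\sqrt n\,L(\sigma)-C\,1_\infty(\sigma).\tag{4.1}$$

Call $\sigma$ *geometric* if it is archimedean and restricts on $k_0$ to the identity or to complex conjugation.

**Lemma 4.1.** *The integral of $L$ over the non-geometric embeddings is at least $V^{-C}\mathsf h$.*

*Proof.* The geometric embeddings contribute at most $CV/d$ to $\mathsf h$. If this is at most $\mathsf h/2$, we are done. Otherwise $d\le CV$ and $\mathsf h\le CV$. Each restriction to $k_0$ has mass $1/d$, so it suffices to find one non-geometric $\sigma$ with $L(\sigma)\ge V^{-C}$.

Suppose $L(\sigma)>0$ for some non-archimedean $\sigma$. By (4.1), some $\gamma\in S^2$ has $|\sigma(\operatorname{tr}\gamma)|>1$. Since $\operatorname{tr}^2\gamma\in k_0$, we get $L(\sigma)\ge(\log2)/(4d)$, as required.

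Otherwise all traces are integral. Let $Z'$ be the product of the spaces $\mathbb H^2$ and $\mathbb H^3$ at the other archimedean places where $\mathcal Q$ splits. It has $j$ factors, with $1\le j<d$. The normalizer of $\mathcal O$ in $\mathcal Q^\times/k_0^\times$ is a congruence lattice $\Gamma_1\supset\Gamma$. Put $Z=\Gamma_1\backslash(\mathbb H^3\times Z')$. This orbifold has two properties.

1. On mean-zero functions, the Laplacian in the first factor is at least $3/4$. This is the Gelbart–Jacquet bound [GJ], transferred by the Jacquet–Langlands correspondence [JL].
2. We have $\operatorname{vol}Z\ge(c/d)^{6j}$. Indeed, by Wang [Wa, Theorem 5.2], a discrete subgroup of a semisimple group without compact factors has a conjugate meeting a certain ball trivially. The radius depends only on the norms of $\operatorname{ad}$ on unit vectors, so it is at least $c$ for all our products. The ball of half that radius contains a product of balls of radius $c/\sqrt d$.

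Suppose that $L<\lambda$ at all places occurring in $Z'$. In each factor choose a point that $S$ moves by less than $2\lambda$. Let $B\subset Z'$ be the product of the $r$-balls about these points. By property 2, we can take $r=V^{-C}$ with $V\operatorname{vol}B\le\frac12\operatorname{vol}Z$.

The set $\{(p,y):y\in\alpha(p)B\}$ is $\Gamma$-invariant. Summing its indicator over $\Gamma\backslash\Gamma_1$ gives an integer-valued function $f$ on $Z$, with $\int f=\operatorname{vol}M\operatorname{vol}B$. So $f$ vanishes on at least half of $Z$. Let $p'$ be uniform in the unit ball about $p$. Property 1, applied to $\sqrt f$, gives
$$c\int f\le\int\mathbb E\,\big|\sqrt{f(p,y)}-\sqrt{f(p',y)}\big|^2\le\int_M\mathbb E\operatorname{vol}\big(\alpha(p)B\,\triangle\,\alpha(p')B\big)\,dp.$$
By (2.2), the right side is at most $(2\eta+Cd\lambda/(\eta r))\int f$ for every $\eta>0$. Taking $\eta$ to be a small absolute constant gives $\lambda\ge cr/d$. ∎

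Fix non-commuting $s_1,s_2\in S$. They have no common fixed point on the sphere. Hence $\operatorname{tr}[s_1^i,s_2^j]\ne2$ for all $i,j\ge1$.

**Proposition 4.2.** *Let $J\ge2$. There are $Q\le(VJ)^C$ and an embedding $\sigma$, with $\Lambda=\Lambda(\sigma)>0$, such that the following hold.*

(a) *For some $\gamma_0$ with $|\gamma_0|\le Q$, the matrix $\sigma(\gamma_0)$ has an eigenvalue of modulus at least $e^\Lambda$.*

(b) *For $1\le i,j\le J$, we have $|\sigma(\operatorname{tr}[s_1^i,s_2^j]-2)|\ge e^{-Q\Lambda}$.*

(c) *We have $\max_{\tau\in\mathcal T}|\sigma(\tau)-\sigma'(\tau)|\ge e^{-Q\Lambda}$.*

(d) *If $\sigma$ is archimedean and $L(\sigma)\le C_0V$, then $\max_{\tau\in\mathcal T}|\sigma(\tau)-\tau|$ and $\max_{\tau\in\mathcal T}|\sigma(\tau)-\bar\tau|$ are both at least $e^{-Q}$.*

*Proof.* We bound the $L\,d\sigma$-mass of the non-geometric embeddings that fail each condition.

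By (4.1), condition (a) holds unless $L\le CQ^{-1/2}\Lambda$. The exceptional mass is at most $CQ^{-1/2}\mathsf h$.

Suppose $a\in K^\times$ satisfies $\log^+|\sigma(a)|\le n\Lambda(\sigma)$ for all $\sigma$. The product formula gives $\int\log^-|\sigma(a)|\le Cn\mathsf h$. So the set where $|\sigma(a)|<e^{-Q\Lambda}$ has mass at most $Cn\mathsf h/Q$. Apply this to the numbers in (b), and to one nonzero $\tau-\bar\tau$. The exceptional mass for (b) and (c) is at most $CJ^3\mathsf h/Q$.

For (d), let $E$ be the set of non-geometric archimedean $\sigma$ with $\max_\tau|\sigma(\tau)-\tau|<e^{-Q}$. Write $|E|$ for its $d\sigma$-measure. Enlarge $E$ to $E^+$ by adding the embeddings that restrict to the identity on $k_0$. For each $\sigma_1\in E$, the $\sigma_2\in E^+$ with a different restriction to $k_0$ have measure $|E|$. For each such pair, some $\tau\in\mathcal T$ satisfies $0<|\sigma_1(\tau)-\sigma_2(\tau)|<2e^{-Q}$.

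Apply the product formula to the nonzero differences between each $\tau$ and its Galois conjugates, and average over the Galois group. This gives
$$|E|^2(Q-\log2)\le C\,\#\mathcal T\,\mathsf h\le CV^3\mathsf h.$$
Since $\mathsf h\ge c$, the part of $E$ where $L\le C_0V$ has $L\,d\sigma$-mass at most $CV^{5/2}Q^{-1/2}\mathsf h$. The same argument applies with $\bar\tau$ in place of $\tau$.

For $Q=(VJ)^C$, the sum of these masses is smaller than the bound in Lemma 4.1. ∎

## 5. Finite-time boundary maps

Fix a small $\eta>0$, to be chosen in Section 7. A quantity is *polynomial* if it is at most $(V/\eta)^C$. An event holds *with high probability* if it fails with probability at most $C\eta^c$.

Apply Proposition 4.2 with $J=\lceil32/\eta^2\rceil$. Let $k$ be the algebraically closed target field of $\sigma$. Let $\rho,\rho':\Gamma\to\mathrm{SL}_2(k)$ be the representations given by $\sigma$ and $\sigma'$, conjugated separately so that
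$$\|\rho(s)\|,\ \|\rho'(s)\|\le e^{2\Lambda}\qquad(s\in S).$$
If $k$ is non-archimedean, replace its absolute value by a power so that $\Lambda=1$. This preserves Proposition 4.2. Thus $\Lambda\ge1$ in all cases.

Give $\mathbb P^1(k)$ the metric $\mathsf d(z,z')=|z\wedge z'|/(|z||z'|)$. A matrix $A\in\mathrm{SL}_2(k)$ distorts it by a factor of at most $\|A\|^2$. Let $g^+\in\mathbb P^1(k)$ be the line spanned by the first longest column of $g$. Taking wedge products of columns gives, for $g,A\in\mathrm{SL}_2(k)$,
$$\mathsf d((gA)^+,g^+)\le\frac{2\|A\|}{\|gA\|\|g\|}\le\frac{2\|A\|^2}{\|g\|^2},\qquad\mathsf d((Ag)^+,Ag^+)\le\frac{2\|A\|^2}{\|g\|^2},\tag{5.1}$$
$$\|Ag\|\ge\tfrac12\|A\|\|g\|\,\mathsf d\big(g^+,(A^{-1})^+\big).\tag{5.2}$$

Let $\pi_T$ be the probability measure on $[0,T]$ with density proportional to $1-e^{-2t}$. Given $p\in\mathbb H^3$, choose $q$ in a uniform direction from $p$, at a distance with law $\pi_T$. Let $\vartheta_p$ be the law of $\alpha(p)^{-1}\alpha(q)$. It depends only on the image of $p$ in $M$. Expectations over $p$ refer to normalized volume on $M$.

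**Lemma 5.1.** *Let $\mathsf k:\Gamma\times\Gamma\to[0,1]$ be a positive semidefinite kernel with $|\mathsf k(sa,sb)-\mathsf k(a,b)|\le\kappa$ for all $s\in S$. Use it to define an inner product on measures on $\Gamma$. Let $l\ge1$. Suppose that $T,1/\kappa\ge(Vl/\eta)^C$ and $\mathbb E\|\vartheta_p\|^2\ge\eta$.*

*Then there is $a\in\Gamma$ such that, for every $\gamma$ with $|\gamma|\le l$, there are $0\le i<j<J$ with $\mathsf k(\gamma^ia,\gamma^ja)\ge\eta^2/32$.*

*Proof.* Put $r=2+\log(1/\eta)$. Let $p'$ be uniform in $B(p,r)$, and put $\beta=\alpha(p)^{-1}\alpha(p')$.

The density of $q$ is a constant multiple of the Green function $\coth d(p,q)-1$, truncated at distance $T$. By the mean value property, averaging over $p'$ does not change this density where $r<d(p,q)<T-r$. So $\mathbb E_{p'}\beta\vartheta_{p'}$ is within $Cr/T$ of $\vartheta_p$ in total variation. Since $p'$ is also uniform in $M$, (2.2) gives
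$$\mathbb E\|\beta\vartheta_{p'}-\vartheta_p\|^2\le\mathbb E\big(\|\beta\vartheta_{p'}\|^2-\|\vartheta_{p'}\|^2\big)+\frac{Cr}T\le Cr\Big(\sqrt\kappa+\frac1T\Big)=:\Delta.$$

Let $\bar\vartheta_n$ be the average of $\vartheta_p$ over $B_n$, and let $n(p)$ be the net point nearest to $p$. Restricting the expectation and using convexity, we obtain, for adjacent $n,n'$,
$$\|\alpha(n)^{-1}\alpha(n')\bar\vartheta_{n'}-\bar\vartheta_n\|^2\le CVe^{2r}\Delta,\qquad\mathbb E\,1_{D(p)\le r-1}\|\bar\vartheta_{n(p)}-\vartheta_p\|^2\le Ce^{2r}\Delta.$$

Put $\vartheta=\bar\vartheta_{n_0}$ and $\Delta'=(V/\eta)^C\sqrt\Delta$. Translation by $\gamma$ increases the norm of a difference of probability measures by at most $2\sqrt{\kappa|\gamma|}$. Following paths in $\mathcal N_0$, and then words in $S$, therefore gives
$$\|\bar\vartheta_n-\vartheta\|\le\Delta',\qquad\|\gamma\vartheta-\vartheta\|\le|\gamma|\big(\Delta'+2\sqrt{\kappa|\gamma|}\big).$$

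With (2.1) and our hypotheses, it follows that $\|\vartheta\|^2\ge\eta/3$. So some point mass $[a]$ satisfies $\langle\vartheta,[a]\rangle\ge\eta/3$. Almost invariance then gives $\langle\vartheta,[\gamma^ia]\rangle\ge\eta/4$ for $|\gamma|\le l$ and $0\le i<J$. Thus
$$\Big\|\sum_{0\le i<J}[\gamma^ia]\Big\|^2\ge J^2\eta^2/16.$$
The diagonal terms contribute at most $J\le J^2\eta^2/32$. So some other term is at least $\eta^2/32$. ∎

A *$T$-step* is a random element $h\in H$ whose law is bi-$K_H$-invariant and for which $\ell(h)$ has law $\pi_T$. This law is invariant under inversion.

**Lemma 5.2.** *Let $x$ have law $m_X$, let $h_1,h_2$ be independent $T$-steps, and put $g_i=\rho(\beta(x,h_i))$.*

(a) *If $u\ge1$ and $T\ge(Vu/\eta)^C$, then $\|g_1\|\ge e^{u\Lambda}$ with high probability.*

(b) *There is $R_0$, with $R_0/\Lambda$ polynomial, such that for every $T\ge(V/\eta)^C$ we have $\mathsf d(g_1^+,g_2^+)>2e^{-R_0}$ with high probability.*

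*Proof.* (a) Use $\mathsf k(a,b)=\|\rho(a^{-1}b)\|^{-1/(u\Lambda)}$, for which $\kappa=0$. It is positive semidefinite because distance is conditionally negative definite on trees and on $\mathbb H^3$ [FH].

Take $\gamma=\gamma_0^n$ with $n=\lceil u\log(64/\eta^2)\rceil$. By Proposition 4.2(a), $\mathsf k(\gamma^ia,\gamma^ja)\le\eta^2/64$ for all $a$ and all $i\ne j$. Lemma 5.1 gives $\mathbb E\|\vartheta_p\|^2<\eta$. Finally,
$$\vartheta_p\{a:\|\rho(a)\|\le e^{u\Lambda}\}\le e\,\langle\vartheta_p,[1]\rangle\le e\,\|\vartheta_p\|.$$

(b) Let $z_0$ be either coordinate line, and use
$$\mathsf k(a,b)=\frac1R\int_R^{2R}\exp\big(-e^{2t}\mathsf d(\rho(a)z_0,\rho(b)z_0)^2\big)\,dt.$$
This is positive semidefinite because $\mathsf d$ is a Euclidean metric or an ultrametric. A generator changes $\log\mathsf d$ by at most $4\Lambda$, so $\kappa\le4\Lambda/R$. Take $R/\Lambda$ to be a sufficiently large polynomial quantity.

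Suppose $\mathbb E\|\vartheta_p\|^2\ge\eta$. Apply Lemma 5.1 to $\gamma=s_1$ and $\gamma=s_2$. For some $1\le i,j<J$, both $\rho(s_1^i)$ and $\rho(s_2^j)$ move the same point $\rho(a)z_0$ by at most $e^{-R+CJ\Lambda}$. After an isometric change of basis, both matrices are within $e^{-R+CJ\Lambda}$ of upper triangular matrices. Their commutator then has trace within $e^{-R+CJ\Lambda}$ of $2$. This contradicts Proposition 4.2(b).

So $\mathbb E\|\vartheta_p\|^2<\eta$. Since $\rho(a)^+$ is the image of one of the two coordinate lines,
$$\mathbb E\sup_z\vartheta_p\{a:\mathsf d(\rho(a)^+,z)\le e^{-2R}/2\}\le C\sqrt\eta.$$
This proves (b), with $R_0=2R+2$, for two independent directions in $\mathbb H^3$.

For two directions in a random plane, the angle $\theta$ between them is uniform, instead of having density $\frac12\sin\theta$. Given the angle, the two laws agree. Hence a failure probability $b$ increases to at most $C\sqrt b$. ∎

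We now use the Følner measure. Write
$$[z_1,z_2,z_3,z_4]=\frac{(z_1-z_3)(z_2-z_4)}{(z_2-z_3)(z_1-z_4)}.$$

**Proposition 5.3.** *There is $R_1$, with $R_1/\Lambda$ polynomial, such that for every $u\ge1$ there is $T\le(Vu/\eta)^C$ with the following property.*

*Suppose an $\varepsilon$-Følner measure exists with $\log(1/\varepsilon)\ge(Vu/\eta)^C$. Let $x$ have law $m_X$, and let $h_1,\dots,h_4$ be independent $T$-steps. Put $g_i=\rho(\beta(x,h_i))$ and $g_i'=\rho'(\beta(x,h_i))$. Then, with high probability:*

- *all eight matrices have norm at least $e^{u\Lambda}$;*
- *each of the quadruples $(g_i^+)$ and $((g_i')^+)$ is $e^{-R_1}$-separated;*
- *the quotient of their cross-ratios is within $e^{-u\Lambda}$ of $1$.*

*Proof.* By Corollary 3.5, we may replace $x$ by a point $y$ with law $\mu$, both in this statement and in Lemma 5.2.

*An intertwiner.* Consider an orbit $\Gamma g_0H\subset Y$. The equations $\bar\gamma W=W\gamma$, for $\gamma\in\Gamma\cap g_0Hg_0^{-1}$, are linear over $K$. They have the invertible complex solution $\bar g_0g_0^{-1}$, so they have an invertible solution over $K$. We obtain $W_0\in\mathrm{SL}_2(k)$ with $\rho'(\gamma)W_0=W_0\rho(\gamma)$ on this stabilizer.

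The formula $W(\Gamma g_0h)=\rho'(\alpha(g_0h))^{-1}W_0\,\rho(\alpha(g_0h))$ therefore defines a function on $Y$. It satisfies
$$\rho'(\beta(y,h))=W(y)\,\rho(\beta(y,h))\,W(yh)^{-1}\qquad(h\in H).\tag{5.3}$$

*The intertwiner is usually not large.* Let $h$ be a $T_1$-step. Write $g=\rho(\beta(y,h))$, $g'=\rho'(\beta(y,h))$, $W_1=W(y)$ and $W_2=W(yh)$. For a suitable polynomial $T_1$, with high probability,
$$\|g\|\ge3e^{R_0},\qquad\mathsf d\big(g^+,(W_1^{-1})^+\big)\ge e^{-R_0},\qquad\mathsf d\big((g^{-1})^+,(W_2^{-1})^+\big)\ge e^{-R_0}.$$
The first inequality is Lemma 5.2(a). The second follows from Lemma 5.2(b) and Cauchy–Schwarz, because $W_1$ depends only on $y$. The third is the second applied to $(yh,h^{-1})$, whose law is within $C\varepsilon T_1$ of that of $(y,h)$.

Put $A=gW_2^{-1}=W_1^{-1}g'$. By (5.2),
$$\|A\|=\|W_2g^{-1}\|\ge\tfrac12e^{-R_0}\|W_2\|\|g\|.$$
So (5.1) gives $\mathsf d(A^+,g^+)\le4e^{R_0}\|g\|^{-2}\le e^{-R_0}/2$. Applying (5.1) again,
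$$\tfrac12e^{-R_0}\le\mathsf d\big(A^+,(W_1^{-1})^+\big)\le2\|g'\|^2/\|W_1\|^2.$$
By (2.2) and Corollary 3.5, $\log\|g'\|\le C\Lambda T_1^2/\eta$ with high probability. Thus $\|W(y)\|\le e^R$ with high probability, where $R/\Lambda$ is polynomial and independent of $u$.

*Conclusion.* Use Lemma 5.2(a) to choose $T$ so that $\log\|g_i\|\ge C(u\Lambda+R+R_0)$ with high probability. By (3.1), the matrices $W(yh_i)$ also have norm at most $e^R$ with high probability. Then (5.3) and (5.1) give
$$\|g_i'\|\ge e^{-2R}\|g_i\|,\qquad\mathsf d\big((g_i')^+,W(y)g_i^+\big)\le Ce^{4R}\|g_i\|^{-2}.$$
The points $g_i^+$ are $e^{-R_0}$-separated, and $W(y)$ preserves cross-ratios. The proposition follows with $R_1=R_0+2R+1$. ∎

## 6. Stability of circle-preserving maps

Fix any probability space of *labels*. A *labelled point* is a point of $\mathbb P^1(\mathbb C)$ together with a label. Random labelled points are drawn from the round measure, with independent labels.

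A *random concyclic quadruple* is $(b\zeta_1,\dots,b\zeta_4)$, with independent labels. Here the $\zeta_i$ are independent and uniform on $\mathbb P^1(\mathbb R)$, and $b\in G$ has a fixed positive continuous density. This law is equivalent to smooth measure on the manifold of concyclic quadruples. We abbreviate cross-ratios by $[z]$, $[\xi z]$ and $[\xi'z]$.

**Lemma 6.1.** *There is an absolute $C_1$ such that, for each $\kappa>0$, some $\eta_0>0$ depending only on $\kappa$ has the following property.*

*Let $\xi,\xi'$ be measurable maps with countable range from labelled points to $\mathbb P^1(k)$. Let $0<s\le\eta_0$ and $0<t\le s^{C_1}$. Suppose that, with probability at least $1-\eta_0$, a random concyclic quadruple has $s$-separated images under both maps and satisfies $|[\xi z]/[\xi'z]-1|\le t$.*

*Then there are $m\in\{0,1,-1\}$, with $m=0$ unless $k=\mathbb C$, and $A\in\mathrm{SL}_2(k)$ with $\|A\|\le s^{-C}$, as follows. Put $\xi^*(z)=\xi'(z)$, $z$ or $\bar z$, according as $m=0$, $1$ or $-1$. With probability at least $1-\kappa$, four independent labelled points have $s$-separated images under each of $\xi,\xi',\xi^*$, and*
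$$\mathsf d(\xi z_i,A\xi^*z_i)\le s^{-C}t,\qquad\left|\frac{[\xi z]}{[\xi'z]}-\Big([z]\big/\overline{[z]}\Big)^m\right|\le Ct.\tag{6.1}$$

*Proof.* In this proof, "most" means with probability tending to $1$ as $\eta_0\to0$, uniformly in all other data. We use finitely many fixed laws on configurations of points, each in the smooth measure class. Absolute continuity lets us pass between them uniformly. Write $a\approx a'$ if $|a/a'-1|\le Ct$. Let $\mathbb T\subset\mathbb C$ be the unit circle, with Haar measure.

Fix a typical labelled point. Use isometries to move it and its two images to $\infty$. For most $z,z'$, the affine coordinates of the points and of their images have modulus at most $1/s$. The differences $z-z'$, $\xi z-\xi z'$ and $\xi'z-\xi'z'$ have modulus at least $s$. Define the symmetric functions
$$\Phi(z,z')=\frac{\xi z-\xi z'}{\xi'z-\xi'z'},\qquad\theta(z,z')=\frac{z-z'}{\bar z-\bar z'}\in\mathbb T.$$

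*Step 1: a functional equation.* Fix a typical pair $a,b$. Use $u=\theta(a,z)$ and $v=\theta(b,z)$ as coordinates for $z$. They identify the sphere with $\mathbb T^2$, up to null sets. The level sets of $u$, $v$ and $u/v$ are the circles through $\{\infty,a\}$, $\{\infty,b\}$ and $\{a,b\}$ respectively.

By hypothesis, $\Phi(a,z)$, $\Phi(b,z)$ and their quotient take approximately equal values at most pairs of points on the respective circles. Choosing a typical representative on each circle gives measurable functions $f_1,f_2,f_3:\mathbb T\to k^\times$ with countable range. For most $z$,
$$\Phi(a,z)\approx f_1(u),\qquad\Phi(b,z)\approx f_2(v),\qquad f_1(u)\approx f_2(v)f_3(u/v).$$

*Step 2: correction to a character.* For *every* $w\in\mathbb T$, the pair $(wu,wv)$ has the same law and the same quotient as $(u,v)$. Hence
$$f_1(wu)/f_1(u)\approx f_2(wv)/f_2(v)$$
for most $(u,v)$. Since $u$ and $v$ are independent, both sides are approximately one constant $\chi(w)$, for most $u$ and $v$. We can choose $\chi$ measurable with countable range. Evaluating at a typical $u$ shows that $\chi(ww')\approx\chi(w)\chi(w')$ for all $w,w'$.

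If $k$ is non-archimedean, then $\chi$ is a homomorphism modulo the subgroup $\{\lambda:|\lambda-1|\le Ct\}$. Its range is countable, so its kernel has positive measure and equals $\mathbb T$. In this case put $m=0$.

If $k=\mathbb C$, then $\omega(w,w')=\log(\chi(w)\chi(w')/\chi(ww'))$ is an additive 2-cocycle of size $O(t)$. Averaging the cocycle identity, as in [Ka], shows that
$$w\mapsto\chi(w)\exp\Big(-\int\omega(w,w')\,dw'\Big)$$
is a measurable homomorphism. It therefore equals $w^m$ for some integer $m$.

In both cases $\chi(w)\approx w^m$. By Fubini's theorem there are constants $\lambda_a,\lambda_b$ such that, for most $z$,
$$\Phi(a,z)\approx\lambda_a\theta(a,z)^m,\qquad\Phi(b,z)\approx\lambda_b\theta(b,z)^m.$$

The first relation determines $m$ from $a$ alone. Indeed, the law of $\theta(a,z)$ has density at most $s^{-C}$, and a nontrivial character is approximately constant only on sets of measure $O(t)$. So one integer $m$ serves for most $b$. Symmetry of $\Phi$ and $\theta$ then gives $\lambda_b\approx\lambda_z$ for most $(b,z)$. Thus there is one constant $\lambda$ with
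$$\Phi(y,z)\approx\lambda\,\theta(y,z)^m\quad\text{for most }(y,z).\tag{6.2}$$
This implies the cross-ratio estimate in (6.1). If $m=0$, fixing $y$ in (6.2) gives the required affine map $A$.

*Step 3: the case $m\ne0$.* Here $k=\mathbb C$. Fix a pair $a,b$ that is typical for (6.2), and put
$$Z=\frac{\xi z-\xi a}{\xi b-\xi a},\qquad Z'=\frac{\xi'z-\xi'a}{\xi'b-\xi'a},\qquad u=\frac{\theta(a,z)}{\theta(a,b)},\qquad v=\frac{\theta(b,z)}{\theta(a,b)}.$$
For most $z$, we have $Z/Z'\approx u^m$, $(Z-1)/(Z'-1)\approx v^m$ and $|u^m-v^m|\ge s$. Solving these equations gives
$$Z=\frac{u^m(1-v^m)}{u^m-v^m}+O(s^{-C}t),\qquad Z'=\frac{1-v^m}{u^m-v^m}+O(s^{-C}t).\tag{6.3}$$
We also have the exact identity $(z-a)/(b-a)=u(1-v)/(u-v)$. For $m=\pm1$, this gives the required $A$.

Suppose $|m|\ge2$. Choose $w$ with $w^m=1$ and $|w-1|\ge1$. Let $\tilde z$ have coordinates $(u,wv)$ and the same label as $z$. This operation preserves Haar measure in the coordinates $(u,v)$. The exact identity gives
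$$|z-\tilde z|\ge|b-a|\,|1-u|/4\ge s^3$$
for most $z$.

By (6.3), the images of $z$ and $\tilde z$ under each of $\xi,\xi'$ differ by $O(s^{-C}t)$. So (6.2) gives
$$\big|(\theta(y,z)/\theta(y,\tilde z))^m-1\big|\le s^{-C}t$$
for most $(y,z)$. But a Möbius map of norm at most $s^{-C}$ sends $z,\tilde z$ to $0,\infty$. Hence, for fixed typical $z$, the law of $\theta(y,z)/\theta(y,\tilde z)$ has density at most $s^{-C}$. The last inequality therefore has conditional probability at most $s^{-C}t$. This is a contradiction when $C_1$ is large. ∎

## 7. Proof of Theorem A

Let $u$ be a sufficiently large polynomial quantity. Suppose that an $\varepsilon$-Følner measure exists with $\log(1/\varepsilon)\ge(Vu/\eta)^C$, and take $T$ from Proposition 5.3. We derive a contradiction for a suitable $\eta=V^{-C}$. This proves the theorem.

Use labels $r\in[0,T]$ with law $\pi_T$. For a labelled point $z=(\zeta,r)$, let $q(z)$ be the point at distance $r$ from $o$ in the direction $\zeta$. The group $G$ acts on $\zeta$ and fixes $r$. For $x\in G$, put
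$$\xi_x(z)=\rho\big(\alpha(x)^{-1}\alpha(xq(z))\big)^+,$$
and define $\xi'_x$ in the same way using $\rho'$. Both maps depend only on $\Gamma x$.

*Change of base point.* Fix $b\in G$ with $\ell(b)\le C$. The points $q(bz)$ and $bq(z)$ lie at equal times on asymptotic rays, so their distance is at most $\ell(b)$. Let $x$ have law $m_X$, and let $\zeta$ be uniform on the sphere or on $\mathbb P^1(\mathbb R)$. By (2.2), (5.1) and the norm bounds in Proposition 5.3, with high probability $|\beta(x,b)|\le C/\eta$ and
$$\mathsf d\big(\xi_x(bz),\ \rho(\beta(x,b))\,\xi_{xb}(z)\big)\le e^{-u\Lambda}.\tag{7.1}$$
The same holds for $\xi'$ and $\rho'$.

Fix a small absolute $\kappa$, and the corresponding $\eta_0$ from Lemma 6.1. In the definition of a random concyclic quadruple, $\ell(b)$ is bounded by an absolute constant outside a set of probability $\eta_0/2$. Apply Proposition 5.3 at $xb$, then (7.1), then Markov's inequality. With high probability in $x$, the maps $\xi_x,\xi_x'$ satisfy the hypothesis of Lemma 6.1, with
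$$s=e^{-R_1-C\Lambda/\eta},\qquad t=e^{-u\Lambda/2}.$$

*Choice of frames.* For $n\in\mathcal N_0$, choose $x_n\in G$ independently and uniformly subject to $x_no\in B_n$. Put $x_{\gamma n}=\gamma x_n$. For an edge $e=(n,n')$, put
$$b_e=x_n^{-1}x_{n'},\qquad\gamma_e=\alpha(n)^{-1}\alpha(n')\in S.$$
The law of $\Gamma x_n$ has density at most $CV$ with respect to $m_X$. The law of $(\Gamma x_n,b_e)$ has density at most $CV$ with respect to $m_X\times\text{Haar}$. There are at most $CV$ orbits of vertices and edges.

So, outside a set of probability $CV^2\eta^c$, two conditions hold. Lemma 6.1 applies at every $x_n$. On every edge, both versions of (7.1) hold outside a $\kappa$-fraction of labelled points. Choose $\eta=V^{-C}$ so that $CV^2\eta^c<1$, and fix such frames.

*Gluing.* Lemma 6.1 gives $m_n$ and $A_n$, depending only on the orbit of $n$. Compare the cross-ratio estimates (6.1) at the two ends of an edge, using (7.1). We find that $([z]/\overline{[z]})^{m_n-m_{n'}}$ is within $s^{-C}t$ of $1$ with probability at least $1/2$. This forces $m_n=m_{n'}$. So all the $m_n$ have a common value $m$.

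Put $b_e^*=\rho'(\gamma_e)$, $b_e$ or $\bar b_e$, according as $m=0$, $1$ or $-1$. By (6.1) and (7.1), the Möbius maps $A_n^{-1}\rho(\gamma_e)A_{n'}$ and $b_e^*$ agree up to $s^{-C}t$ at three $s$-separated points. Their norms are at most $s^{-C}$. Since $u$ is large,
$$A_n^{-1}\rho(\gamma_e)A_{n'}=\pm b_e^*+O(e^{-u\Lambda/4}).$$

For $\gamma\in S$, multiply these relations along a path of length at most $CV$ from $n_0$ to $\gamma n_0$. Each $b_e^*$ has norm at most $e^{2\Lambda}$. With $A=A_{n_0}$ and $x=x_{n_0}$, we obtain
$$A^{-1}\rho(\gamma)A=\pm\gamma^*+O(e^{-u\Lambda/8}),\tag{7.2}$$
where $\gamma^*$ is $\rho'(\gamma)$, $x^{-1}\gamma x$ or $\overline{x^{-1}\gamma x}$, respectively.

The signs disappear in products of squares. So, for every $\tau\in\mathcal T$, the number $\sigma(\tau)$ is within $e^{-u\Lambda/16}$ of $\sigma'(\tau)$, $\tau$ or $\bar\tau$, respectively.

Take $u>16Q$. If $m=0$, this contradicts Proposition 4.2(c). If $m=\pm1$, then $\sigma$ is archimedean and (7.2) gives $L(\sigma)\le C_0V$. This contradicts Proposition 4.2(d). ∎

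## 8. Consequences

*Proof of Theorem B.* Take finitely many leaves of finite area. Truncate their cusps along horocycles whose total length tends to zero, and apply Theorem A. The total area is at most $N$. Each such leaf has area at least $2\pi$. ∎

*Proof of Theorem C.* Let $\Sigma$ be a leaf of infinite area, and let $\Omega\subset\Sigma$ be a compact connected subsurface with boundary length $l$. If $l\ge s_M$, Theorem A gives $\operatorname{area}\Omega\le2Nl/s_M$.

If $l<s_M$, every boundary curve has trivial or parabolic holonomy. It therefore bounds a disc or a cusp in $\Sigma$, whose area is at most the length of the curve. One of these regions contains $\Omega$, since otherwise they would, together with $\Omega$, cover $\Sigma$ with finite area. Thus $\operatorname{area}\Omega\le l$.

So the Cheeger constant of $\Sigma$ is at least $s_M/(2N)$. Cheeger's inequality gives $\lambda_0(\Sigma)\ge s_M^2/(16N^2)$ for the bottom of the spectrum. If $\delta=\delta(\Gamma_P)>1/2$, the Elstrodt–Patterson–Sullivan formula [Su] gives $\lambda_0(\Sigma)=\delta(1-\delta)\le1-\delta$. If $\delta\le1/2$, there is nothing to prove. ∎

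*Proof of Corollary D.* By Theorem B and disc packing, each closed leaf has diameter at most $CN/s_M$. Lift it to a plane through a point $p$ of the given domain. The side pairings of its Dirichlet polygon centered at $p$ then lie in a computable finite subset of $\Gamma$.

For each subset of this finite set, test whether it preserves an oriented plane in which its Dirichlet half-planes, about some point, have compact intersection. This is a decidable first-order statement over the real algebraic numbers. A subset that passes determines a unique unoriented plane, whose stabilizer is cocompact. Every closed leaf occurs in the resulting finite list. ∎

## References

[BFMS] U. Bader, D. Fisher, N. Miller, M. Stover, *Arithmeticity, superrigidity, and totally geodesic submanifolds*, Ann. of Math. 193 (2021).

[BF] E. Breuillard, K. Fujiwara, *On the joint spectral radius for isometries of non-positively curved spaces and uniform growth*, Ann. Inst. Fourier 71 (2021); arXiv:1804.00748.

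[BLM] B. Basilio, C. Lee, J. Malionek, *Totally geodesic surfaces in hyperbolic 3-manifolds: algorithms and examples*, SoCG 2024; arXiv:2403.12397.

[BLR] M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).

[Br] E. Breuillard, *A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline{\mathbb Q})$ and nonamenable subgroups*, Ann. of Math. 174 (2011).

[BU] G. Baldi, D. Urbanik, *Effective atypical intersections and applications to orbit closures*, preprint (2024).

[DR] J. Dodziuk, B. Randol, *Lower bounds for $\lambda_1$ on a finite-volume hyperbolic manifold*, J. Differential Geom. 24 (1986).

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[FH] J. Faraut, K. Harzallah, *Distances hilbertiennes invariantes sur un espace homogène*, Ann. Inst. Fourier 24 (1974).

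[GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. 11 (1978).

[HZ] T. Hu, R. Zhang, *Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients*, arXiv:2611.03514.

[JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, Springer, 1970.

[Ka] D. Kazhdan, *On $\varepsilon$-representations*, Israel J. Math. 43 (1982).

[LM] E. Lindenstrauss, A. Mohammadi, *Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$*, Invent. Math. 231 (2023).

[MM] G. Margulis, A. Mohammadi, *Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces*, Ergodic Theory Dynam. Systems 42 (2022).

[MO] A. Mohammadi, H. Oh, *Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold*, Compos. Math. 159 (2023).

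[MR] C. Maclachlan, A. Reid, *The Arithmetic of Hyperbolic 3-Manifolds*, Graduate Texts in Math. 219, Springer, 2003.

[So] O. N. Solan, *Critical exponent gap and leafwise dimension*, arXiv:2404.00700.

[Su] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).

[Wa] H.-C. Wang, *Discrete nilpotent subgroups of Lie groups*, J. Differential Geom. 3 (1969).
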